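\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Phase-field approximation of stochastic mean curvature flow]{Phase-field approximation of probabilistically weak and strong solutions of the stochastic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Allen--Cahn equation with multiplicative noise, white in time and coloured in space, converges in law along subsequences to the mean curvature flow with a random normal velocity. The result holds in every dimension and past singularities, provided that the variance of the noise is a constant $\gamma\in(0,1)$. The limit is a process of sets of finite perimeter. It solves the flow in the sense of distributions, has a square integrable second fundamental form and satisfies an energy inequality. This yields global weak solutions for space-dependent normal noise. Convergence of the energies, which is a hypothesis in the corresponding deterministic theorems and can fail there, turns out to be enforced by the noise. For spatially constant noise we also prove weak--strong uniqueness and convergence in probability to the classical solution.
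\end{abstract}

\maketitle

\section{Introduction}

We are concerned with sets $E_t$ in the torus $\T=\R^d/\mathbb Z^d$, $d\ge2$, that move by the stochastic mean curvature flow
\begin{equation}\label{SMCF}
\mathsf V\dd t=\kappa\dd t+\sum_{k=1}^\infty g_k\circ\mathrm dW^k\qquad\text{on }\partial E_t,\quad t\in(0,T).
\end{equation}
Here $T>0$ is arbitrary, $\mathsf V$ is the outer normal velocity, $\kappa$ is the mean curvature (negative for balls), and $W^k$ are independent real Wiener processes. The functions $g_k$ satisfy
\begin{enumerate}
\item[$(\mathbf G_1)$] $g_k\in C^\infty(\T)$ and $\sum_k\|g_k\|_{C^j}^2<\infty$ for every $j\in\mathbb N$,
\item[$(\mathbf G_2)$] $\sum_kg_k^2\equiv\gamma$ for a constant $\gamma\in(0,1)$.
\end{enumerate}
This covers the spatially constant noise $\sqrt\gamma\,W^1$ and every spatially smooth and stationary Wiener field of variance $\gamma$. We write $\Lambda=\sum_k|\nabla g_k|^2$. The energy associated with \eqref{SMCF} is the total variation
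$$
\J(v)=|\nabla v|(\T)\quad\text{for }v\in BV(\T),\qquad\J(v)=\infty\quad\text{otherwise}.
$$

Since the flow develops singularities, we approach it through the Allen--Cahn equation
\begin{equation}\label{AC}
\mathrm du=\Big(\Delta u+\frac2{\eps^2}u(1-u^2)\Big)\dd t+\frac{1-u^2}\eps\sum_{k=1}^\infty g_k\circ\mathrm dW^k,\qquad u(0)=u^0_\eps,
\end{equation}
with $\eps\in(0,1]$. The noise in \eqref{AC} tilts the double-well potential without moving its wells. The corresponding regularized energy is
$$
\J_\eps(u)=\frac38\int_\T\Big(\eps|\nabla u|^2+\frac{(1-u^2)^2}\eps\Big)\dd x.
$$

Without noise, \eqref{AC} converges to the level set flow \cite{ESS} and to a Brakke flow \cite{Il}. Convergence to a distributional ($BV$) solution in the sense of \cite{LuS} was proved in \cite{LaS} under the hypothesis that the time-integrated energies converge. This hypothesis can fail, because several interfaces may collapse onto each other \cite{BS}.

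The stochastic flow goes back to \cite{KO}. For spatially constant noise there are short-time classical solutions \cite{DLN} and pathwise viscosity solutions \cite{LS1}, and the noise can prevent fattening \cite{DLN,SY}. Graphs were treated in \cite{EvR} in the plane and, for spatially constant noise, in \cite{HRvR,DHR} in higher dimensions. The derivations from the Allen--Cahn equation in \cite{Fu,We,LS2} use an additive forcing that is constant in space and smoothed in time. A different perturbation, the transport by a random vector field, was studied in \cite{Yip} by a time-stepping scheme and in \cite{RW}, where tightness of the phase fields is proved. To our knowledge, two problems have remained open for \eqref{SMCF}: the existence of global solutions for general sets when the noise depends on space, and the derivation of the flow past singularities from a phase-field equation with noise that is white in time.

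We solve both problems under $(\mathbf G_1)$ and $(\mathbf G_2)$. In comparison with \cite{Fu,We,LS2}, our noise is white in time and depends on space, but it is multiplicative. In comparison with \cite{HRvR,DHR}, the interface need not be a graph. In comparison with \cite{LuS,LaS}, convergence of the energies is a conclusion, even for ill-prepared data.

The limit passage follows the method that Ba\v nas and Ondrej\'at \cite{BO} developed for the stochastic total variation flow. They formulate probabilistically weak solutions by an inequality in expectation against It\^o test processes (see also \cite{GT}). They verify it first for test processes that are continuous functions on the canonical path space, pass to the limit by lower semicontinuity, and conclude by density. Neither the Skorokhod nor the martingale representation theorem is required. Three additional observations make the method work for \eqref{AC}.
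\begin{itemize}
\item The It\^o correction of $\J_\eps$ consists of terms of order $\eps^{-2}$, but together with the dissipation they form a sum of squares. This is a diffuse counterpart of the area estimate for graphs in \cite{DHR}.
\item The quadratic variation of the phase field counts interfaces with multiplicity, whereas the It\^o--Stratonovich correction counts them with orientation. Comparing the two excludes higher multiplicities.
\item Fluctuations of the transition profile contribute a term of order one to the drift. It disappears when the level sets are averaged with the weight $(1-u^2)^{(2-\gamma)/(2+\gamma)}$.
\end{itemize}

Section~\ref{sec_pf} fixes the notation and Section~\ref{sec_main} contains the statements. The energy estimates are derived in Section~\ref{sec_est}, and higher multiplicities are excluded in Section~\ref{sec_mult}. Section~\ref{sec_tight} deals with tightness. The two main theorems are proved in Sections~\ref{sec_weak} and~\ref{sec_strong}, and two auxiliary arguments are deferred to the appendices.

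\section{Phase-field approximation}\label{sec_pf}

The scalar product and the norm of $\mathbb L^2=L^2(\T)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. We abbreviate $\int=\int_\T\mathrm dx$ and $\iint=\int_0^T\!\int_\T\mathrm dx\dd t$. The kernel $\rho_\delta$ is a standard even mollifier supported in the ball of radius $\delta$. Constants $C$ never depend on $\eps$ or $\delta$.

\begin{assumption}\label{ass}
The data $u^0_\eps\in C^\infty(\T;(-1,1))$ are deterministic and $\sup_\eps\J_\eps(u^0_\eps)<\infty$. As $\eps\to0$, we have $u_\eps^0\to2\chi^0-1$ in $\mathbb L^2$ and $\J_\eps(u_\eps^0)\to e^0$, for some $\chi^0\in BV(\T;\{0,1\})$ and $e^0\in\R$.
\end{assumption}

The data are called well prepared if $e^0=\J(\chi^0)$. Such data exist for every $\chi^0\in BV(\T;\{0,1\})$: take the recovery sequence of the Modica--Mortola theorem \cite{Mo}, mollify it, and multiply it by a factor slightly smaller than one.

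The substitution $u=\tanh(r/\eps)$ turns \eqref{AC} into an equation with additive noise,
$$
\mathrm dr=\Big(\Delta r-\frac2\eps\tanh\Big(\frac r\eps\Big)(|\nabla r|^2-1)\Big)\dd t+\sum_kg_k\dd W^k.
$$
Pathwise, $r-\sum_kg_kW^k$ solves a scalar semilinear parabolic equation with quadratic growth in the gradient, and it is bounded by the maximum principle. The classical theory \cite[Chapter V]{LSU} provides a unique global solution, which is adapted and smooth in $x$. Thus $|u|<1$, and $r$ is a continuous semimartingale in every Sobolev space $H^j(\T)$. This justifies our uses of It\^o's formula.

We attach the following quantities to $u=u_\eps$ and display the index $\eps$ only when needed:
\begin{gather*}
z=1-u^2,\qquad z'=-2u,\qquad p=|\nabla u|,\qquad\nu=\frac{\nabla u}p,\qquad\Pi=\mathrm{Id}-\nu\otimes\nu,\\
w=\Delta u-\frac{zz'}{\eps^2},\qquad\xi=\eps p-z,\qquad\A=D^2u-\frac{z'p}\eps\,\nu\otimes\nu,\qquad m=\frac{3z^2}{4\eps}.
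\end{gather*}
On $\{p=0\}$ we let $\nu$ be a fixed unit vector; note that $\A=D^2u=0$ a.e.\ on this set. The function $w$ is the drift in \eqref{AC}, $\xi$ measures the deviation from the optimal profile, and
\begin{equation}\label{wA}
w=\tr\A+\eps^{-2}z'\xi.
\end{equation}

Let $\pi(\mathrm du)=\frac34z\dd u$, which is a probability measure on $[-1,1]$. For $F\in C^2([-1,1])$ we put
$$
\bar F=\int_{-1}^1F\dd\pi,\qquad f=\tfrac34zF,\qquad G_F(u)=\int_{-1}^uf(s)\dd s.
$$
The phase indicator is $v=G_1(u)=\frac14(1+u)^2(2-u)\in[0,1]$. One checks directly that
\begin{gather}
|\nabla v|=\tfrac34zp,\qquad\J_\eps(u)=\J(v)+\frac3{8\eps}\int\xi^2,\qquad\int m\le2\J_\eps(u),\label{elem1}\\
|u-(2v-1)|^2+v(1-v)+|G_F(u)-\bar Fv|\le C_F\,\eps m.\label{elem2}
\end{gather}

\section{Summary of the main results}\label{sec_main}

For $\chi\in BV(\T;\{0,1\})$ we denote by $\nu=\nabla\chi/|\nabla\chi|$ the inner normal, and again $\Pi=\mathrm{Id}-\nu\otimes\nu$.

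\begin{definition}\label{def_bv}
Consider a stochastic basis carrying independent $(\mathcal F_t)$-Wiener processes $W^k$. Let $\chi$ be an adapted process with continuous paths in $L^2(\T;\{0,1\})$ such that $\chi_0=\chi^0$ and $\E\sup_{t\le T}\J(\chi_t)<\infty$. We call $\chi$ a $BV$ solution of \eqref{SMCF} with data $(\chi^0,e^0)$ if there is a measurable field $A$ of symmetric matrices, with $A\nu=0$ and $\kappa:=\tr A$, that has the following properties.

\emph{(a)} Almost surely, for a.e.\ $t$ and all $X=X(x,\nu)\in C^1(\T\times\R^d;\R^d)$,
\begin{equation}\label{curv}
\int_\T\big(\Pi:\nabla_xX+A:\nabla_\nu X-\kappa\,\nu\cdot X\big)\dd|\nabla\chi_t|=0.
\end{equation}

\emph{(b)} For every $\psi\in C^\infty(\T)$, almost surely for all $t\in[0,T]$,
\begin{equation}\label{motion}
\begin{split}
(\chi_t-\chi^0,\psi)={}&\int_0^t\!\int_\T\Big(\big(1-\tfrac\gamma2\big)\kappa\psi-\tfrac\gamma2\,\nu\cdot\nabla\psi\Big)\dd|\nabla\chi_s|\dd s\\
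&+\sum_k\int_0^t\!\int_\T g_k\psi\dd|\nabla\chi_s|\dd W^k.
\end{split}
\end{equation}

\emph{(c)} For every stopping time $\tau\le T$,
\begin{equation}\label{energy}
\E\J(\chi_\tau)+\E\int_0^\tau\!\int_\T\Big(\big(1-\tfrac\gamma2\big)\kappa^2+\tfrac\gamma2|A|^2\Big)\dd|\nabla\chi_t|\dd t\le e^0+\frac12\E\int_0^\tau\!\int_\T\Lambda\dd|\nabla\chi_t|\dd t.
\end{equation}
\end{definition}

\begin{remark}\label{rem_def}
Condition (a) is the divergence theorem on the interface. It says that $A$ is the second fundamental form, in an oriented version of Hutchinson's definition \cite{Hu}. Condition (b) is the It\^o form of \eqref{SMCF}. Indeed, for smooth sets the It\^o--Stratonovich correction is $-\frac12\sum_k\int_{\partial E_t}g_k(\nu\cdot\nabla(g_k\psi)+\kappa g_k\psi)$, and $\sum_kg_k\nabla g_k=0$ by $(\mathbf G_2)$. For smooth solutions the second variation of the area gives \eqref{energy} as an equality, with $e^0=\J(\chi^0)$ and with $\sum_k|\Pi\nabla g_k|^2$ in place of $\Lambda$. Hence (c) is sharp for spatially constant noise.
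\end{remark}

We work on the Polish space
$$
\mathbf Z=C([0,T];L^2(\T;[0,1]))\times C([0,T])^{\mathbb N}
$$
with canonical process $Z=(\chi,W^1,W^2,\dots)$ and canonical filtration $(\mathcal Z_t)$.

\begin{thm}\label{main1}
Let $(\mathbf G_1)$, $(\mathbf G_2)$ and Assumption~\ref{ass} hold. Every sequence $\eps\to0$ has a subsequence along which the laws of $Z_\eps=(v_\eps,W^1,W^2,\dots)$ converge weakly to a probability measure $\mu$ on $\mathbf Z$. Under $\mu$, with the $\mu$-augmented canonical filtration, $\chi$ is a $BV$ solution of \eqref{SMCF} with data $(\chi^0,e^0)$. Moreover, along this subsequence,
\begin{equation}\label{enconv}
\lim_{\eps\to0}\E\int_0^T\J_\eps(u_\eps(t))\dd t=\E_\mu\int_0^T\J(\chi_t)\dd t.
\end{equation}
In particular, for every $\chi^0\in BV(\T;\{0,1\})$ there is a probabilistically weak $BV$ solution with data $(\chi^0,\J(\chi^0))$.
\end{thm}
\begin{proof}
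Combine Propositions~\ref{prop_tight} and~\ref{prop_M} with Theorem~\ref{thm_weak}.
\end{proof}

The second result concerns the spatially constant noise, $g_1=\sqrt\gamma$ and $g_k=0$ for $k\ge2$.

\begin{definition}\label{def_cl}
Let $\tau\le T$ be a stopping time for the filtration of $W^1$. Let $(E_t)_{t\le\tau}$ be open sets with non-empty boundary, with $E_0$ deterministic, whose signed distance $\varrho$ (positive in $E_t$) is adapted to this filtration and continuous in $(t,x)$. We call $(E_t)_{t\le\tau}$ a classical solution if, for some deterministic $r_0\in(0,1)$, the following holds on $\{|\varrho|<r_0\}$:
\begin{itemize}
\item the derivative $b=\partial_t(\varrho-\sqrt\gamma\,W^1)$ exists;
\item $\varrho$, $b$ and their space derivatives up to order four are continuous and bounded by a deterministic constant;
\item $b=\Delta\varrho$ on $\{\varrho=0\}$.
\end{itemize}
\end{definition}

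We refer to \cite{DLN} for the short-time existence theory. Only the listed properties will be used.

\begin{thm}\label{main2}
Let the noise be spatially constant with $\gamma\in(0,1)$, let $(E_t)_{t\le\tau}$ be a classical solution, and let $\chi^0=\mathbf 1_{E_0}$. Then every $BV$ solution with data $(\chi^0,\J(\chi^0))$ satisfies $\chi_t=\mathbf 1_{E_t}$ for all $t\le\tau$ almost surely. For well-prepared data,
$$
\lim_{\eps\to0}\E\sup_{t\le\tau}\|u_\eps(t)-(2\cdot\mathbf 1_{E_t}-1)\|=0.
$$
\end{thm}
\begin{proof}
This is the content of Section~\ref{sec_strong}.
\end{proof}

\begin{remark}
Both bounds on $\gamma$ matter. For $\gamma=0$ the convergence \eqref{enconv} may fail, cf.\ \cite{BS}. For $\gamma>1$ the a priori estimate \eqref{apriori} below is false, see Appendix~\ref{app_gamma}. We make no claim about the limit for $\gamma\ge1$ or for non-constant variance. We also do not prove uniqueness after singularities or for space-dependent noise.
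\end{remark}

\section{A priori estimates}\label{sec_est}

We write $\J_\eps=\J_\eps(u(t))$ and define the dissipation
$$
\D_\eps=\frac34\int\Big((1-\gamma)\eps w^2+\frac\gamma2\eps\big((\tr\A)^2+|\A|^2\big)+\frac\gamma{\eps^3}\xi^2(2\eps p+z)\Big).
$$

\begin{lemma}\label{lem_id}
With $N_\eps=-\frac34\sum_k\int_0^\cdot(zw,g_k)\dd W^k$ we have
\begin{equation}\label{enid}
\mathrm d\J_\eps+\D_\eps\dd t=\tfrac12(\Lambda,m)\dd t+\mathrm dN_\eps.
\end{equation}
\end{lemma}
\begin{proof}
Put $h=p^2+\eps^{-2}z^2$ and $\mathcal E=\frac43\J_\eps=\frac\eps2\int h$. The $\mathbb L^2$-gradient of $\mathcal E$ is $-\eps w$. Let $\mathsf D_k$ denote differentiation along the vector field $u\mapsto\eps^{-1}g_kz$, which is the constant direction $g_k$ in the variable $r$. It\^o's formula reads
$$
\mathrm d\mathcal E=\Big(-\int\eps w^2+\frac12\sum_k\mathsf D_k^2\mathcal E\Big)\dd t+\sum_k\mathsf D_k\mathcal E\dd W^k.
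$$
Since $z''=-2$ and $\frac\eps2\mathsf D_kh=z\nabla g_k\cdot\nabla u+g_kz'h$, we have
\begin{align*}
\mathsf D_k\mathcal E&=-(zw,g_k)=\int\big(z\nabla g_k\cdot\nabla u+g_kz'h\big),\\
\mathsf D_k^2\mathcal E&=\frac1\eps\int\big(z^2|\nabla g_k|^2+4zz'g_k\nabla g_k\cdot\nabla u+2g_k^2(z'^2-z)h\big).
\end{align*}
The middle term vanishes after summation over $k$. It therefore suffices to prove
\begin{equation}\label{sos}
\frac2\eps\int(z'^2-z)h=\int\Big(2\eps w^2-\eps(\tr\A)^2-\eps|\A|^2-\frac2{\eps^3}\xi^2(2\eps p+z)\Big).
\end{equation}
As $(zz')'=z'^2-2z$, an integration by parts gives
$$
\int2\eps w^2=\int\Big(2\eps(\Delta u)^2+\frac4\eps(z'^2-2z)p^2+\frac2{\eps^3}z^2z'^2\Big).
$$
The field $p\nabla u$ is $C^1$ with $\dv(p\nabla u)=p\Delta u+pD^2u\,\nu\cdot\nu$, and $\int|D^2u|^2=\int(\Delta u)^2$. Hence
\begin{align*}
\int\eps\big((\tr\A)^2+|\A|^2\big)&=\int\Big(2\eps(\Delta u)^2-2z'\dv(p\nabla u)+\frac2\eps z'^2p^2\Big)\\
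&=\int\Big(2\eps(\Delta u)^2-4p^3+\frac2\eps z'^2p^2\Big).
\end{align*}
Finally,
$$
\frac2{\eps^3}\xi^2(2\eps p+z)=4p^3-\frac6\eps zp^2+\frac2{\eps^3}z^3.
$$
Subtracting the last two expressions from the first yields \eqref{sos}.
\end{proof}

\begin{lemma}\label{lem_ap}
The following estimates hold:
\begin{gather}
\E\sup_{t\le T}\J_\eps+\E\int_0^T\D_\eps\dd t\le C,\label{apriori}\\
\int\big(\eps w^2+\eps|\A|^2+\eps^{-3}\xi^2+\eps^{-2}\xi^2p\big)\le C\D_\eps,\label{coerc}\\
\E\iint\big|m-|\nabla v|\big|+\E\int_0^T\big(\J_\eps-\J(v)\big)\dd t\le C\eps.\label{equi}
\end{gather}
Moreover, $N_\eps$ is a martingale.
\end{lemma}
\begin{proof}
By \eqref{wA}, $\eps^{-3}z'^2\xi^2=\eps(w-\tr\A)^2$. Since $z'^2+4z=4$ and $0<\gamma<1$, this gives \eqref{coerc}. We have $(\Lambda,m)\le C\J_\eps$. So \eqref{enid}, localization and Gronwall's lemma bound $\sup_t\E\J_\eps$ and $\E\int_0^T\D_\eps\dd t$. Further,
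$$
\sum_k(zw,g_k)^2\le\gamma\Big(\int z|w|\Big)^2\le C\J_\eps\D_\eps.
$$
By the Burkholder--Davis--Gundy inequality, up to any localizing time,
$$
\E\sup|N_\eps|\le C\big(\E\sup\J_\eps\big)^{1/2}\Big(\E\int_0^T\D_\eps\dd t\Big)^{1/2}.
$$
Together with \eqref{enid} this proves \eqref{apriori} and the martingale property. Finally, \eqref{elem1} and \eqref{coerc} give $\int|m-|\nabla v||=\frac3{4\eps}\int z|\xi|\le C\eps(\J_\eps\D_\eps)^{1/2}$ and $\J_\eps-\J(v)\le C\eps^2\D_\eps$, whence \eqref{equi}.
\end{proof}

Next we derive the diffuse version of \eqref{motion}. It involves the operator
$$
\mathcal Lf=\big(1-\tfrac\gamma2\big)z'f-\big(1+\tfrac\gamma2\big)zf'.
$$
For random fields we write $h_1\approx h_2$ if $h_1-h_2=\dv Y+R$ with $\E\iint(|Y|+|R|)\le C\eps$.

\begin{lemma}\label{lem_G}
Let $F\in C^2([-1,1])$ and $f=\frac34zF$. Then
\begin{equation}\label{eqG}
\mathrm dG_F(u)=\big(\tfrac\gamma2\Delta G_F(u)+q_F\big)\dd t+F(u)\,m\sum_kg_k\dd W^k,
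\end{equation}
where, with constants depending on $F$, $\int|q_F|\le C(\J_\eps\D_\eps)^{1/2}$ and
\begin{align}
f\,\A\nu\cdot\nu&\approx-\eps^{-2}zf'\xi,\label{nn}\\
q_F&\approx\big(1-\tfrac\gamma2\big)f\tr(\Pi\A)+\eps^{-2}\xi\,\mathcal Lf.\label{qF}
\end{align}
\end{lemma}
\begin{proof}
The It\^o drift of $G_F(u)$ is $fw+\frac\gamma2\eps^{-2}z(fz)'$. Since $\eps p=z+\xi$,
$$
\Delta G_F(u)=f\Delta u+f'p^2=fw+\eps^{-2}z(fz)'+\eps^{-2}f'\xi(2z+\xi).
$$
Thus \eqref{eqG} holds with
\begin{equation}\label{qdef}
q_F=\big(1-\tfrac\gamma2\big)fw-\tfrac\gamma2\eps^{-2}f'\xi(2z+\xi).
\end{equation}
The bound on $q_F$ follows from $|f|\le Cz$, from $2z+\xi=\eps p+z$, and from \eqref{coerc}.

Let $F_0=\frac34F$ and $Y=F_0(u)\xi\nabla u$. This field is $C^1$, and $\int|Y|\le C\eps(\J_\eps\D_\eps)^{1/2}$. On $\{p>0\}$ we have $\nabla\xi=\eps\A\nu$, so that $\nabla\xi\cdot\nabla u=(z+\xi)\A\nu\cdot\nu$. Using also $\Delta u=\tr\A+z'p/\eps$, we obtain a.e.
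\begin{align*}
\dv Y&=f\A\nu\cdot\nu+F_0\xi(\A\nu\cdot\nu+\tr\A)+\eps^{-1}\xi p\,(f'+F_0'\xi)\\
&=f\A\nu\cdot\nu+\eps^{-2}zf'\xi+\Big[F_0\xi(\A\nu\cdot\nu+\tr\A)+\eps^{-2}f'\xi^2+\eps^{-1}F_0'\xi^2p\Big].
\end{align*}
By \eqref{coerc}, the $L^1(\T)$-norm of the bracket is at most $C\eps\D_\eps$. This proves \eqref{nn}. To obtain \eqref{qF}, insert $w=\tr(\Pi\A)+\A\nu\cdot\nu+\eps^{-2}z'\xi$ into \eqref{qdef}, then use \eqref{nn} and $\eps^{-2}f'\xi^2\approx0$.
\end{proof}

\section{Absence of higher multiplicities}\label{sec_mult}

Put $v_\delta=\rho_\delta*v$ and $m_\delta=\rho_\delta*m$. Oppositely oriented interfaces at a distance much smaller than $\delta$ cancel in $\nabla v_\delta$. Their energy is recorded by the excess
$$
\mathcal X_{\eps,\delta}=\J_\eps-\J(v_\delta)\ge\J(v)-\J(v_\delta)\ge0.
$$

\begin{proposition}\label{prop_ex}
There is $\delta_0>0$ such that, for $\delta\le\delta_0$ and $\eps\le\delta^2$,
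$$
\E\int_0^T\mathcal X_{\eps,\delta}\dd t\le C\sqrt{\delta|\log\delta|}.
$$
\end{proposition}
\begin{proof}
The argument is an occupation time estimate for $v_\delta$. Define $S\in C^2([0,1])$ by
$$
S''(s)=\frac1{s(1-s)+\delta},\qquad S(\tfrac12)=S'(\tfrac12)=0.
$$
Then $|S|+|S'|\le C|\log\delta|$ and $S''\le1/\delta$. We mollify \eqref{eqG} with $F=1$ and apply It\^o's formula to $\int S(v_\delta)$. For fixed $\eps$ the stochastic integrand is bounded, and $\E\iint|q_1|\le C$. Therefore
\begin{equation}\label{occ}
\E\iint S''(v_\delta)\Big(\sum_k\big(\rho_\delta*(g_km)\big)^2-\gamma|\nabla v_\delta|^2\Big)\le C|\log\delta|.
\end{equation}
For $|x-x'|\le2\delta$,
$$
\sum_kg_k(x)g_k(x')=\gamma-\frac12\sum_k\big(g_k(x)-g_k(x')\big)^2\ge\gamma-2\|\Lambda\|_\infty\delta^2=:\gamma_\delta.
$$
Since $m\ge0$, the sum in \eqref{occ} is at least $\gamma_\delta m_\delta^2$. We choose $\delta_0\le\frac14$ so that $\gamma_\delta\ge\gamma/2$. From $|\nabla v_\delta|\le C/\delta$ we get $(\gamma-\gamma_\delta)S''(v_\delta)|\nabla v_\delta|^2\le C|\nabla v_\delta|$. Hence \eqref{occ} and \eqref{apriori} imply
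$$
\E\iint S''(v_\delta)\big(m_\delta^2-|\nabla v_\delta|^2\big)\le C|\log\delta|.
$$
Let $\lambda=(m_\delta-|\nabla v_\delta|)_+$. As $|\nabla v_\delta|\le\rho_\delta*|\nabla v|$, we have
$$
m_\delta^2-|\nabla v_\delta|^2\ge\lambda^2-2|\nabla v_\delta|\big(|\nabla v_\delta|-m_\delta\big)_+\ge\lambda^2-\frac C\delta\,\rho_\delta*\big|m-|\nabla v|\big|.
$$
By \eqref{equi},
$$
\E\iint S''(v_\delta)\lambda^2\le C|\log\delta|+C\eps\delta^{-2}\le C|\log\delta|.
$$
On the other hand, \eqref{elem2} and $\int|v_\delta-v|\le\delta\J(v)$ give
$$
\E\iint\frac1{S''(v_\delta)}\le\E\iint\big(v(1-v)+|v_\delta-v|+\delta\big)\le C\delta.
$$
So $\E\iint\lambda\le C\sqrt{\delta|\log\delta|}$ by the Cauchy--Schwarz inequality. Since $\int m-\J(v_\delta)\le\int\lambda$, the claim follows from \eqref{equi}.
\end{proof}

As a consequence, the noise coefficient in \eqref{eqG} is close to a continuous function of $v\in\mathbb L^2$.

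\begin{corollary}\label{cor_noise}
Let $\delta\le\delta_0$, $\eps\le\delta^2$ and $\Theta=\mathcal X_{\eps,\delta}+\int|m-|\nabla v||+\delta\J_\eps$. Then $\E\sup_t\Theta\le C$ and $\E\int_0^T\Theta\dd t\le C\sqrt{\delta|\log\delta|}$. For $\varphi\in C^1(\T)$ and $F\in C^2([-1,1])$,
$$
\big|(F(u)m,\varphi)-\bar F\,(|\nabla v_\delta|,\varphi)\big|\le C_F\|\varphi\|_{C^1}\Theta.
$$
\end{corollary}
\begin{proof}
The bounds on $\Theta$ follow from $\Theta\le C\J_\eps$, Lemma~\ref{lem_ap} and Proposition~\ref{prop_ex}. By linearity we may assume $0\le F\le1$. Put $G=G_F(u)$ and $\tilde G=G_{1-F}(u)$, so that $G+\tilde G=v$ and $|\nabla G|+|\nabla\tilde G|=|\nabla v|$. The functions $\rho_\delta*|\nabla G|-|\rho_\delta*\nabla G|$ and $\rho_\delta*|\nabla\tilde G|-|\rho_\delta*\nabla\tilde G|$ are non-negative. By the triangle inequality, their integrals add up to at most $\mathcal X_{\eps,\delta}$. Now pair the five functions
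$$
F(u)m,\qquad|\nabla G|,\qquad\rho_\delta*|\nabla G|,\qquad|\rho_\delta*\nabla G|,\qquad\bar F|\nabla v_\delta|
$$
with $\varphi$. Up to the factor $C\|\varphi\|_{C^1}$, the consecutive differences are bounded by $\int|m-|\nabla v||$, by $\delta\J_\eps$, by $\mathcal X_{\eps,\delta}$, and by $\delta^{-1}\int|G-\bar Fv|\le C\delta\J_\eps$. The last inequality uses \eqref{elem2}.
\end{proof}

\section{Tightness properties of the phase-field approximation}\label{sec_tight}

\begin{proposition}\label{prop_tight}
Along any sequence $\eps\to0$ the laws of $Z_\eps$ are tight on $\mathbf Z$. Under every limit point $\mu$, the $W^k$ are independent $(\mathcal Z_t)$-Wiener processes, $\chi$ takes values in $\{0,1\}$, $\chi_0=\chi^0$ and $\E_\mu\sup_t\J(\chi_t)<\infty$.
\end{proposition}
\begin{proof}
Stop the process when $\J_\eps+\int_0^t\D_\eps\dd s$ reaches a large number $R$. By \eqref{apriori}, this happens before time $T$ with probability at most $C/R$. The stopped process $v_\eps$ lives in the compact set $\{0\le v\le1,\ \J(v)\le R\}\subset\mathbb L^2$, on which Fourier series converge uniformly. By Lemma~\ref{lem_G}, each of its Fourier coefficients has a drift bounded in $L^2(0,T)$ and a bounded diffusion coefficient, uniformly in $\eps$. Tightness follows from Kolmogorov's criterion and the Arzel\`a--Ascoli theorem.

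The independence of the increments of $(W^k)$ from the past is expressed by bounded continuous functions on $\mathbf Z$, so it passes to the limit. The remaining claims follow from \eqref{elem1}, \eqref{elem2}, \eqref{apriori}, Assumption~\ref{ass} and the Portmanteau theorem, because $\J$ is lower semicontinuous.
\end{proof}

From now on $\eps\to0$ along a subsequence for which the laws converge to $\mu$. On $\mathbf Y=\mathbf Z\times[0,T]\times\T$ consider the finite measure
$$
M(\mathrm dZ,\mathrm dt,\mathrm dx)=|\nabla\chi_t|(\mathrm dx)\dd t\,\mu(\mathrm dZ),
$$
and fix a Borel version $\nu:\mathbf Y\to\mathbb S^{d-1}$ of the inner normal. For a function $\Psi(Z,t,x,\theta,u)$ on $\mathbf Y'=\mathbf Y\times\mathbb S^{d-1}\times[-1,1]$ we write $\Psi_\eps=\Psi(Z_\eps,t,x,\nu_\eps,u_\eps)$, and we define measures on $\mathbf Y'$ by
$$
M_\eps(\Psi)=\E\iint\Psi_\eps\,m_\eps,\qquad M_0(\Psi)=\int_{\mathbf Y}\int_{-1}^1\Psi(Z,t,x,\nu,u)\dd\pi\dd M.
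$$
The proof of the next statement adapts that of Reshetnyak's continuity theorem, cf.\ \cite{AFP}.

\begin{proposition}\label{prop_M}
The measures $M_\eps$ converge weakly to $M_0$, and \eqref{enconv} holds.
\end{proposition}
\begin{proof}
The function $\int_0^T\J(\rho_\delta*\chi_t)\dd t$ is continuous on $\mathbf Z$. It is bounded by $C/\delta$ and by $\int_0^T\J(\chi_t)\dd t$. Corollary~\ref{cor_noise} with $F=\varphi=1$ therefore gives $\limsup_\eps M_\eps(1)\le M(\mathbf Y)$. It also gives, for compact $K\subset\mathbf Z$ and $\eps\le\delta^2$,
$$
M_\eps(Z\notin K)\le C\delta^{-1}\,\mathbb P[Z_\eps\notin K]+C\sqrt{\delta|\log\delta|}.
$$
Hence $(M_\eps)$ is tight, and any limit point $M'$ has mass at most $M(\mathbf Y)$.

Let $\Phi\in C_b(\mathbf Z)$, $F\in C^2([-1,1])$, and let $X(t,x)$ be a smooth vector field. By \eqref{equi} and \eqref{elem2},
$$
M_\eps(\Phi F\,X\cdot\theta)=-\E\Big[\Phi(Z_\eps)\iint G_F(u_\eps)\dv X\Big]+O(\eps)\longrightarrow\bar F\int_{\mathbf Y}\Phi\,X\cdot\nu\dd M.
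$$
Such products determine finite vector measures. Thus $M'(B\cdot\theta)=M_0(B\cdot\theta)$ for every bounded Borel field $B$ on $\mathbf Y\times[-1,1]$. The choice $B=\nu$ gives
$$
M(\mathbf Y)=M'(\nu\cdot\theta)\le M'(1)\le M(\mathbf Y),
$$
so $\theta=\nu$ holds $M'$-a.e. Taking for $B$ arbitrary bounded multiples of $\nu$, we get $M'=M_0$. Finally, \eqref{enconv} follows from $M_\eps(1)\to M(\mathbf Y)$ and \eqref{equi}.
\end{proof}

We also need a variant of the compactness theorem for measure-function pairs of \cite{Hu}.

\begin{lemma}\label{lem_pair}
Let $h_\eps$ be random fields with $\E\iint h_\eps^2m_\eps\le C$. Along a subsequence there is $h\in L^2(M\otimes\pi)$, called the weak limit of $h_\eps$, such that
$$
\E\iint\Psi_\eps h_\eps m_\eps\to M_0(\Psi h)\qquad\text{for all }\Psi\in C_b(\mathbf Y').
$$
If $\Psi\ge0$, then $M_0(\Psi h^2)\le\liminf_\eps\E\iint\Psi_\eps h_\eps^2m_\eps$. Both statements remain true if $\Psi$ is multiplied by the indicator of a time interval.
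\end{lemma}
\begin{proof}
The argument is given in Appendix~\ref{app_pair}.
\end{proof}

By \eqref{apriori} and \eqref{coerc}, the lemma applies to the entries of
$$
a_\eps=\frac{\eps\A}z\qquad\text{and to}\qquad y_\eps=\frac\xi{\eps z}.
$$
We pass to a further subsequence and denote the weak limits by $a$ and $y$. They are functions of $(Z,t,x,u)$. For later use we note that
\begin{equation}\label{dict}
\tfrac34z\A=a_\eps m_\eps,\qquad\tfrac34\eps^{-2}z\xi=y_\eps m_\eps,\qquad\frac{\eps w}z=\tr a_\eps+z'y_\eps.
\end{equation}

\section{Construction of a probabilistically weak $BV$ solution}\label{sec_weak}

\begin{thm}\label{thm_weak}
Under $\mu$, the process $\chi$ satisfies Definition~\ref{def_bv} with $A=\int_{-1}^1\Pi a\Pi\dd\pi$.
\end{thm}
\begin{proof}
We identify in turn the curvature, the stochastic integral and the drift, and then prove the energy inequality. Throughout, $\Phi\in C_b(\mathbf Z)$, $F\in C^2([-1,1])$ and $f=\frac34zF$.

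\medskip
{\bf(i)} By Sard's theorem, almost every level set of $u_\eps(t)$ is a smooth closed hypersurface. Its second fundamental form is $\Pi D^2u\,\Pi/p=\Pi\A\Pi/p$. The divergence theorem on these hypersurfaces and the coarea formula give, for $X$ as in \eqref{curv} evaluated at $(x,\nu_\eps)$,
$$
\int f(u)\big(p\,\Pi:\nabla_xX+\Pi\A\Pi:\nabla_\nu X-\tr(\Pi\A)\,\nu\cdot X\big)=0.
$$
We multiply by $\Phi(Z_\eps)\phi(t)$ with $\phi\in C([0,T])$, integrate in time and take expectations. By \eqref{equi}, \eqref{dict}, Proposition~\ref{prop_M} and Lemma~\ref{lem_pair}, the limit is
$$
M_0\Big(\Phi\phi F\big(\Pi:\nabla_xX+\Pi a\Pi:\nabla_\nu X-\tr(\Pi a)\,\nu\cdot X\big)\Big)=0.
$$
For $F=1$ and $X$ in a countable dense set, this gives \eqref{curv}. Now let $X$ be independent of $\nu$, and subtract $\bar F$ times the identity for $F=1$. We find
\begin{equation}\label{kappa}
\int_{-1}^1F\tr(\Pi a)\dd\pi=\bar F\kappa\qquad M\text{-a.e.}
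\end{equation}

\medskip
{\bf(ii)} Fix $\psi\in C^\infty(\T)$ and $t\in[0,T]$. We claim that
\begin{equation}\label{stoch}
\E\Big[\Phi(Z_\eps)\sum_k\int_0^t(F(u_\eps)m_\eps,g_k\psi)\dd W^k\Big]\longrightarrow\bar F\,\E_\mu\Big[\Phi\sum_k\int_0^tH_k\dd W^k\Big],
\end{equation}
where $H_k(s)=\int_\T g_k\psi\dd|\nabla\chi_s|$. Put $H^\delta_k(s)=(|\nabla\rho_\delta*\chi_s|,g_k\psi)$. Then $H^\delta$ is an adapted, bounded and continuous map from $[0,T]\times\mathbf Z$ to $\ell_2$. By Corollary~\ref{cor_noise}, $(\mathbf G_1)$ and the Burkholder--Davis--Gundy inequality, replacing the integrand on the left of \eqref{stoch} by $\bar FH_k^\delta(Z_\eps)$ costs at most
$$
C\,\E\Big(\int_0^T\Theta^2\dd s\Big)^{1/2}\le C\big(\E\sup_s\Theta\big)^{1/2}\Big(\E\int_0^T\Theta\dd s\Big)^{1/2}\le C(\delta|\log\delta|)^{1/4}.
$$
Under $\mu$ the measures $|\nabla\rho_\delta*\chi_s|$ converge weakly to $|\nabla\chi_s|$ as $\delta\to0$, with masses at most $\sup_s\J(\chi_s)$. So $\E_\mu(\int_0^T|H^\delta-H|_{\ell_2}^2\dd s)^{1/2}\to0$ by dominated convergence. It thus suffices to prove \eqref{stoch} with the integrand $\bar FH^\delta$ on the left and $H^\delta$ on the right.

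Here we use simple test processes as in \cite{BO}. Let $H^{\delta,n}$ arise from $H^\delta$ by freezing it at the left endpoints of the uniform partition with $n$ intervals and discarding the components $k>n$. The integral $\sum_k\int_0^tH_k^{\delta,n}\dd W^k$ is a finite sum, hence a continuous function on $\mathbf Z$. Its second moment is bounded uniformly in $\eps$. The required convergence therefore holds for $H^{\delta,n}$. Moreover, $\int_0^T|H^\delta-H^{\delta,n}|^2_{\ell_2}\dd s$ is continuous on $\mathbf Z$ and tends to zero boundedly as $n\to\infty$. Letting $\eps\to0$ and then $n\to\infty$, we obtain \eqref{stoch} from It\^o's isometry.

\medskip
{\bf(iii)} Let $\mathcal R$ be the left-hand side of \eqref{motion} minus its right-hand side. We test \eqref{eqG} with $\psi$, integrate over $[0,t]$, multiply by $\Phi(Z_\eps)$ and take expectations. By \eqref{elem2} we may replace $G_F(u_\eps)$ by $\bar Fv_\eps$, and in the limit $(\chi_s,\Delta\psi)=-\int_\T\nu\cdot\nabla\psi\dd|\nabla\chi_s|$. The term $q_F$ is treated by \eqref{qF}, \eqref{dict} and \eqref{kappa}; observe that $\mathcal Lf/z$ is continuous on $[-1,1]$. Together with \eqref{stoch} this yields
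\begin{equation}\label{defect}
\Big(\int_{-1}^1f\dd u\Big)\,\E_\mu[\Phi\mathcal R]=\int_{\mathbf Y}\Phi\,\mathbf 1_{[0,t]}\,\psi\Big(\int_{-1}^1y\,\mathcal Lf\dd u\Big)\dd M.
\end{equation}
Since $y\in L^2(M\otimes\pi)$, the right-hand side is bounded in modulus by $C(\int_{-1}^1(\mathcal Lf)^2z^{-1}\dd u)^{1/2}$, with $C$ independent of $f$.

The variable $\mathcal R$ does not depend on $f$, so we are free to choose $f$ near the kernel of $\mathcal L$. With $\alpha=\frac{2-\gamma}{2+\gamma}>0$ we have $\mathcal L(z^\alpha)=0$. Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The functions $f_j=z^\alpha\vartheta(jz)$ have compact support in $(-1,1)$ and are therefore admissible. We compute
$$
\mathcal Lf_j=-\big(1+\tfrac\gamma2\big)z'z^\alpha\,jz\,\vartheta'(jz),\qquad\int_{-1}^1\frac{(\mathcal Lf_j)^2}z\dd u\le Cj^{-2\alpha}.
$$
Since $\int_{-1}^1f_j\dd u\to\int_{-1}^1z^\alpha\dd u>0$, we conclude that $\E_\mu[\Phi\mathcal R]=0$ for all $\Phi$. This proves \eqref{motion} for each $t$, and for all $t$ simultaneously by continuity.

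We now return to \eqref{defect} with $F=1$, for which $\mathcal Lf=-\frac34\gamma zz'$. As $\mathcal R=0$ and $\gamma>0$, we get $\int_{-1}^1z'y\dd\pi=0$ $M$-a.e. Passing to the limit in \eqref{nn} with $F=1$ gives $\int_{-1}^1(a\nu\cdot\nu+z'y)\dd\pi=0$ $M$-a.e. Consequently
\begin{equation}\label{means}
\int_{-1}^1\tr a\dd\pi=\int_{-1}^1(\tr a+z'y)\dd\pi=\kappa\qquad M\text{-a.e.}
\end{equation}

\medskip
{\bf(iv)} Let $0\le t_1<\dots<t_n=T$. For $j<n$ let $h_j:\mathbf Z\to[0,1]$ be a continuous function of the path up to time $t_j$, and let $h_n=1$. The weights $\beta_j=h_j\prod_{i<j}(1-h_i)$ are $\mathcal Z_{t_j}$-measurable and sum to one. Therefore $\E\sum_j\beta_j(Z_\eps)N_\eps(t_j)=\E N_\eps(T)=0$, and \eqref{enid} gives
$$
\sum_j\E\Big[\beta_j(Z_\eps)\Big(\J(v_\eps(t_j))+\int_0^{t_j}\big(\D_\eps-\tfrac12(\Lambda,m_\eps)\big)\dd t\Big)\Big]\le\J_\eps(u_\eps^0).
$$
The first term is lower semicontinuous under convergence in law, and the term with $\Lambda$ converges by Proposition~\ref{prop_M}. By \eqref{dict},
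$$
\D_\eps\ge\int\Big((1-\gamma)(\tr a_\eps+z'y_\eps)^2+\frac\gamma2(\tr a_\eps)^2+\frac\gamma2|\Pi a_\eps\Pi|^2\Big)m_\eps.
$$
We apply Lemma~\ref{lem_pair} to each square, then Jensen's inequality with respect to $\pi$, and then \eqref{means}. The result is
$$
\sum_j\E_\mu\Big[\beta_j\Big(\J(\chi_{t_j})+\int_0^{t_j}\!\int_\T\Big(\big(1-\tfrac\gamma2\big)\kappa^2+\tfrac\gamma2|A|^2-\tfrac12\Lambda\Big)\dd|\nabla\chi_t|\dd t\Big)\Big]\le e^0.
$$
If $\tau$ is a stopping time with values in $\{t_1,\dots,t_n\}$, we let $h_j\to\mathbf 1_{[\tau=t_j]}$ $\mu$-a.s.\ for $j<n$ and obtain \eqref{energy} by dominated convergence. A general $\tau$ is a decreasing limit of such stopping times. Then \eqref{energy} follows from Fatou's lemma, the continuity of $\chi$ and the lower semicontinuity of $\J$.
\end{proof}

\section{Convergence to the classical probabilistically strong solution}\label{sec_strong}

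Conditions (b) and (c) combine into a stochastic variational inequality.

\begin{lemma}\label{lem_svi}
Let $\chi$ be a $BV$ solution. Let $\mathrm d\psi=\psi^0\dd t+\sum_k\psi^k\dd W^k$, where $\psi(0)$ is deterministic and $\psi$, $\psi^0$, $(\psi^k)_{k\ge1}$ are bounded progressively measurable processes with values in $C^2(\T)$, $C(\T)$, $C(\T;\ell_2)$, respectively. Then, for every stopping time $\tau\le T$,
$$
\E\big[\J(\chi_\tau)+(\chi_\tau,\psi(\tau))\big]\le e^0+(\chi^0,\psi(0))+\E\int_0^\tau\Big((\chi_t,\psi^0)+\int_\T Q\dd|\nabla\chi_t|\Big)\dd t,
$$
where $Q=(1-\frac\gamma2)(\kappa\psi-\kappa^2)-\frac\gamma2(|A|^2+\nu\cdot\nabla\psi)+\sum_kg_k\psi^k+\frac12\Lambda$.
\end{lemma}
\begin{proof}
By \eqref{motion}, $\rho_\delta*\chi(x)$ is a semimartingale for each $x$. Apply the product rule to $\psi(x)\,\rho_\delta*\chi(x)$ and integrate in $x$. The stochastic integrals have mean zero because $\E\sup_t\J(\chi_t)<\infty$. Take expectations, let $\delta\to0$ by dominated convergence, and add \eqref{energy}.
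\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We use the relative energy of the deterministic weak--strong uniqueness theory \cite{FHLS}. The new terms created by the noise will be absorbed by $|A|^2$.

\medskip
{\bf(i)} In the tube $\{|\varrho|<r_0\}$ put $n=\nabla\varrho$ and $B=D^2\varrho$. Differentiating $|n|^2=1$ in space and time gives
\begin{equation}\label{dist}
Bn=0,\qquad D^3\varrho[n,\cdot,\cdot]=-B^2,\qquad n\cdot\nabla\Delta\varrho=-|B|^2,\qquad n\cdot\nabla b=0.
\end{equation}
Choose $\eta\in C_c^\infty((-r_0,r_0))$ with $\eta(0)=1$ and $0\le\eta(s)\le1-s^2$ for $|s|<r_0$. Below, $\eta,\eta',\eta''$ are evaluated at $\varrho$. The test process $\psi=\dv(\eta n)=\eta'+\eta\Delta\varrho$ satisfies, up to time $\tau$,
$$
\mathrm d\psi=\Delta\big(\eta b+\tfrac\gamma2\eta'\big)\dd t+\sqrt\gamma\,(\eta''+\eta'\Delta\varrho)\dd W^1.
$$
Define the relative energy by
$$
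\mathcal H(t)=\J(\chi_t)+(\chi_t,\psi(t))=\int_\T e\dd|\nabla\chi_t|,\qquad e=1-\eta\,\nu\cdot n.
$$
Since $\mathcal H(0)=0$ and $\Lambda=0$, Lemma~\ref{lem_svi} gives
\begin{equation}\label{rel}
\E\mathcal H(t\wedge\tau)\le\E\int_0^{t\wedge\tau}\!\int_\T I\dd|\nabla\chi_s|\dd s,
\end{equation}
where
$$
I=\big(1-\tfrac\gamma2\big)(\kappa\psi-\kappa^2)-\nu\cdot\nabla(\eta b)-\tfrac\gamma2\big(|A|^2+\eta''\nu\cdot n+\nu\cdot\nabla\psi-2\eta''-2\eta'\Delta\varrho\big).
$$

\medskip
{\bf(ii)} We write $I_1\simeq I_2$ if
$$
\Big|\int_\T(I_1-I_2)\dd|\nabla\chi_s|\Big|\le C\int_\T\big(e+\sqrt e\,|A-\eta B|\big)\dd|\nabla\chi_s|.
$$
In the tube $e=1-\eta+\frac\eta2|\nu-n|^2$. Hence $\varrho$, $\eta'$, $\nu-n$ and $b-\Delta\varrho$ are $O(\sqrt e)$ there. The quantities $1-\eta$ and $1-\nu\cdot n$ are $O(e)$, and by \eqref{dist} so are $B\nu\cdot\nu$ and $D^3\varrho[\nu,\nu,\nu]$. Note also that $\kappa-\eta\Delta\varrho=\tr(A-\eta B)$, and that terms of size $O(|A|e)$ are $\simeq0$.

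We expand $I$. The terms with $\eta''$ add up to $\gamma\eta''(1-\nu\cdot n)\simeq0$. The terms with $\eta'$ are
$$
\eta'\Big(\big(1-\tfrac\gamma2\big)\kappa-b\,\nu\cdot n-\tfrac\gamma2\Delta\varrho\,\nu\cdot n+\gamma\Delta\varrho\Big)\simeq\big(1-\tfrac\gamma2\big)\eta'(\kappa-\eta\Delta\varrho)\simeq0.
$$
Therefore
\begin{equation}\label{I}
I\simeq\big(1-\tfrac\gamma2\big)\big[-\kappa^2+\kappa\eta\Delta\varrho-\eta\,\nu\cdot\nabla b\big]+\tfrac\gamma2\big[-|A|^2-\eta\,\nu\cdot\nabla b-\eta\,\nu\cdot\nabla\Delta\varrho\big].
\end{equation}

For $X=\eta bn$ we have
$$
\Pi:\nabla_xX=\eta'b|\Pi n|^2-\eta(\nu\cdot n)\,\nu\cdot\nabla b+\eta b(\Delta\varrho-B\nu\cdot\nu).
$$
So \eqref{curv} yields $-\eta\,\nu\cdot\nabla b\simeq\eta b(\kappa-\Delta\varrho)\simeq\eta\Delta\varrho(\kappa-\eta\Delta\varrho)$. The first bracket in \eqref{I} is thus $\simeq-(\kappa-\eta\Delta\varrho)^2$.

For $X=\eta B\nu$ we have $\nabla_\nu X=\eta B$, $\nu\cdot X=O(e)$ and
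$$
\Pi:\nabla_xX=\eta\,\nu\cdot\nabla\Delta\varrho-\eta'(\nu\cdot n)B\nu\cdot\nu-\eta D^3\varrho[\nu,\nu,\nu].
$$
So \eqref{curv} yields $\eta\,\nu\cdot\nabla\Delta\varrho\simeq-\eta A:B$. By \eqref{dist}, the vector $\nabla(b-\Delta\varrho)-|B|^2n$ is orthogonal to $n$. It vanishes on $\{\varrho=0\}$, where $b=\Delta\varrho$, so it is $O(|\varrho|)$ and its product with $\nu$ is $O(e)$. This means that $\eta\,\nu\cdot\nabla b\simeq\eta\,\nu\cdot\nabla\Delta\varrho+\eta^2|B|^2$. The second bracket in \eqref{I} is thus $\simeq-|A-\eta B|^2$.

Altogether,
$$
I\simeq-\big(1-\tfrac\gamma2\big)(\kappa-\eta\Delta\varrho)^2-\tfrac\gamma2|A-\eta B|^2,
$$
and Young's inequality gives $\int_\T I\dd|\nabla\chi_s|\le C\mathcal H(s)$.

\medskip
{\bf(iii)} By \eqref{rel} and Gronwall's lemma, almost surely $\mathcal H(t)=0$ for a dense set of $t\in[0,\tau]$. For such $t$ the measure $|\nabla\chi_t|$ is carried by $\{\varrho=0\}$, so $\chi_t$ is constant on each component of $\{\varrho\ne0\}$. Following $\pm\nabla\varrho$, one sees that each component contains a ball of radius $r_0/2$. Hence $\|\chi_t-\mathbf 1_{E_t}\|\in\{0\}\cup[c,1]$ for a fixed $c>0$. This function of $t$ is continuous and vanishes at $t=0$, so it vanishes on $[0,\tau]$.

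\medskip
{\bf(iv)} The pair $(\tau,\mathbf 1_{E_{\cdot\wedge\tau}})$ is a measurable function of $W^1$ with values in $[0,T]\times C([0,T];\mathbb L^2)$. Thus $K=\sup_{t\le\tau}\|\chi_t-\mathbf 1_{E_t}\|\in[0,1]$ is a function on $\mathbf Z$. For well-prepared data, Theorem~\ref{main1} and step (iii) show that $K=0$ almost surely under every limit point $\mu$. By Lusin's theorem, the pair is continuous on a closed set $\Gamma\subset C([0,T])$ of Wiener measure at least $1-\delta$. Then $\mathbf 1_\Gamma(W^1)K$ is upper semicontinuous on $\mathbf Z$, and the Portmanteau theorem gives $\limsup_{\eps\to0}\E K(Z_\eps)\le\delta$. As $\delta$ is arbitrary, the last assertion of the theorem follows from \eqref{elem2} and \eqref{apriori}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem_pair}}\label{app_pair}

The signed measures $\sigma_\eps(\Psi)=\E\iint\Psi_\eps h_\eps m_\eps$ satisfy $|\sigma_\eps|(U)\le CM_\eps(U)^{1/2}$ for all Borel sets $U\subset\mathbf Y'$. They are therefore bounded and tight, and a subsequence converges weakly to some $\sigma$. The Cauchy--Schwarz inequality and Proposition~\ref{prop_M} give $|\sigma(\Psi)|\le CM_0(\Psi^2)^{1/2}$. Hence $\sigma=hM_0$ with $h\in L^2(M_0)$, and we identify this space with $L^2(M\otimes\pi)$.

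For $\Psi\ge0$ and $\Xi\in C_b(\mathbf Y')$, the inequality $h_\eps^2\ge2h_\eps\Xi_\eps-\Xi_\eps^2$ shows that
$$
\liminf_\eps\E\iint\Psi_\eps h_\eps^2m_\eps\ge M_0\big(\Psi(2h\Xi-\Xi^2)\big).
$$
Now let $\Xi\to h$ in $L^2(M_0)$. Finally, $M_0$ does not charge time slices. By the bound on $|\sigma_\eps|$, the indicator of a time interval can therefore be approximated by continuous functions in both statements. \qed

\section{Failure of the energy estimate for $\gamma>1$}\label{app_gamma}

Take the noise $\sqrt\gamma\,W^1$ and the constant datum $u_\eps^0=\tanh Y_0$, where $Y_0>0$ is determined by $z^2=\eps$. Then $\J_\eps(u^0_\eps)=\frac38$ and $\eps/16\le\exp(-4Y_0)\le\eps$. The solution is $u(t)=\tanh Y_{t/\eps^2}$, where
$$
\mathrm dY=2\tanh Y\dd s+\sqrt\gamma\dd\tilde W
$$
for a Wiener process $\tilde W$. In particular $Y_s\le Y_0+2s+\sqrt\gamma\,\tilde W_s$. The right-hand side reaches zero with probability $\exp(-4Y_0/\gamma)$. Conditionally on this event, the hitting time has mean $Y_0/2=o(\eps^{-2})$. When $Y=0$ the energy equals $\frac3{8\eps}$. For small $\eps$ we therefore have
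$$
\E\sup_{t\le T}\J_\eps(u(t))\ge c\,\eps^{1/\gamma-1},
$$
which is unbounded as $\eps\to0$ if $\gamma>1$.

\end{document}
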